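# The Forcing Axiom for Souslin Proper Forcing Decides the Continuum

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove that the forcing axiom for Souslin proper forcing notions, with $\aleph_1$ dense sets, implies Todorcevic's Open Colouring Axiom for arbitrary sets of reals, and implies $2^{\aleph_0}=\aleph_2$. Borel forcing notions suffice. This answers Shelah's question on the forcing axioms for nep and for Souslin proper forcing, in all three of its forms. We also show that the axiom for Souslin proper forcing puts no bound on $2^{\aleph_1}$.

## Annotated Content

**Section 0: Introduction.** We state the question and the answer, and say what is taken from earlier work.

**Section 1: Basic definitions.** To two open graphs that cover the pairs of distinct reals we attach a Borel forcing notion.

**Section 2: There are enough neighbours.** We prove the two combinatorial facts needed for density and for properness.

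**Section 3: The forcing is Souslin proper.** We find generic conditions over countable models that need not be elementary submodels.

**Section 4: One forcing serves every set of reals.** We derive the Open Colouring Axiom, and a decomposition theorem for continuous colourings.

**Section 5: The continuum is $\aleph_2$.** We code every real in an initial segment of an unbounded family, and count the codes.

**Section 6: But $2^{\aleph_1}$ may be large.** The axiom can be forced over any model of CH without collapsing cardinals.

**Section 7: Open problems.**

## 0. Introduction

The idea behind this paper is the following.

**Thesis 0.1.** *A definable forcing notion can do useful work on a set of reals that its definition never mentions.*

We first fix the class of forcing notions. It is due to Judah and Shelah [JS].

**Definition 0.2.**

1. A *candidate* is a countable transitive model of $\mathrm{ZFC}^-$ + "$\mathcal P(\omega)$ exists".
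2. A forcing notion $\mathbb Q$, whose conditions are reals, is *Souslin proper* if for some real $\rho$:
   - (a) membership in $\mathbb Q$, the order and incompatibility are $\Sigma^1_1(\rho)$;
   - (b) for every candidate $N$ with $\rho\in N$ and every $p\in\mathbb Q^N$, there is a condition $q$, stronger than $p$, above which every dense open subset of $\mathbb Q^N$ from $N$ is predense.
3. $\mathrm{Ax}(\mathbb Q)$ says that any $\aleph_1$ dense subsets of $\mathbb Q$ are met by one directed set. $\mathrm{Ax}[\text{Souslin proper}]$ says this for every Souslin proper $\mathbb Q$.

Shelah [Sh1] introduced the wider class of nep (non-elementary proper) forcing notions and the forcing axioms for it. The last problem in §12 of that paper asks:

**Question 0.3.** Does $2^{\aleph_0}=\aleph_2$ follow from

- (a) $\mathrm{Ax}_{\omega_1}[\text{nep}]$?
- (b) $\mathrm{Ax}_{\omega_1}[(\aleph_1,\aleph_1)\text{-nep}]$?
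- (c) the corresponding axiom for Souslin proper forcing?

Recall the Open Colouring Axiom of Todorcevic [To].

> **OCA.** If $X$ is a separable metrizable space and $G\subseteq X^2$ is open, symmetric and irreflexive, then either $X$ contains an uncountable $G$-clique, or $X$ is a countable union of sets containing no $G$-edge.

**Theorem 0.4.** *Assume $\mathrm{Ax}(\mathbb Q)$ for every Souslin proper $\mathbb Q$ whose set of conditions, order and incompatibility relation are Borel. Then OCA holds and $2^{\aleph_0}=\aleph_2$.*

So the answer to all three parts of 0.3 is yes (see 3.2). The conclusion cannot be improved to $2^{\aleph_1}=\aleph_2$:

**Theorem 0.5.** *If CH holds, then some cardinal preserving forcing extension satisfies $\mathrm{Ax}[\text{Souslin proper}]$. Hence this axiom is consistent with arbitrarily large $2^{\aleph_1}$.*

**Earlier work.** Todorcevic and Veličković proved that PFA implies $2^{\aleph_0}=\aleph_2$ (see [Ve]), and Moore [Mo2] proved this from the bounded form of PFA. Those arguments use forcing notions defined from uncountable objects. In the other direction, substantial fragments of PFA are consistent with a large continuum, by Asperó and Mota [AM].

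The closest result is due to Moore [Mo1]: OCA, together with the open colouring axiom of Abraham, Rubin and Shelah [ARS], implies $2^{\aleph_0}=\aleph_2$. Our debts are these.

- (a) Diagonalizing against closed sets without edges, and assigning colours to points in advance, come from [ARS] and [To]. Section 2 adapts these methods.
- (b) The counting argument in §5 follows [Mo1], and rests on Todorcevic's oscillation method. Using a further real as a marker is an idea found in Veličković and Woodin [VW]. We give the argument in full, since we obtain only part of the axiom of [ARS].

There are two new points. First, the diagonalization can be performed generically, on all reals, by a Borel forcing notion. The set $X$ then enters only through the dense sets. Second, this forcing has generic conditions over all candidates.

Apart from the absoluteness theorems of Mostowski and Shoenfield, and the iteration facts stated in §6, we quote one theorem.

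**Theorem 0.6** (Todorcevic [To]). *OCA implies $\mathfrak b=\aleph_2$.*

**Notation.** As in [Sh1], $p\le q$ means that $q$ is the stronger condition. In §§1–4 a *real* is a member of $2^\omega$. A *box* in $(2^\omega)^n$ is a product of basic clopen sets. There are countably many boxes, so a set of boxes is regarded as a real. "Bounded" refers to eventual domination in $\omega^\omega$, and $\mathfrak b$ is the least size of an unbounded set.

## 1. Basic definitions

**Convention 1.1.** A *cover* is a pair $\bar G=(G_0,G_1)$ of open symmetric subsets of $(2^\omega)^2$ such that
$$G_0\cup G_1=\{(u,v):u\ne v\}.$$
The two sets may overlap. Until the end of §3 we fix a cover, and a real $\rho$ that lists boxes with union $G_0$ and boxes with union $G_1$. For $k<\omega$ we write $G_k$ for $G_{k\bmod 2}$.

**Definition 1.2.**

1. Let $\bar k\in\omega^n$. Tuples $\bar u,\bar v\in(2^\omega)^n$ are *$\bar k$-neighbours* if $(u_i,v_i)\in G_{k_i}$ for every $i<n$. A set of tuples is *$\bar k$-free* if no member of it has a $\bar k$-neighbour in it.
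2. An *ideal* is a countable set $Y$ of reals such that $\rho\in Y$ and $Y$ contains every real arithmetical in finitely many of its members. The least ideal is $Y_*$.
3. A closed set $C\subseteq(2^\omega)^n$ is *coded in* $Y$ if the set of boxes meeting $C$ belongs to $Y$.
4. A function $\varphi$ from a set of reals to $\{0,1\}$ is *good over* $Y$ if no tuple $\bar z$ of distinct members of $\mathrm{Dom}(\varphi)$ lies in a $\varphi(\bar z)$-free closed set coded in $Y$. Here $\varphi(\bar z)=\langle\varphi(z_i):i<n\rangle$.

We allow $n=0$, in which case the empty tuple is its own neighbour. For $n\geq1$ singletons are free. So the domain of a function good over $Y$ is disjoint from $Y$.

**Fact 1.3.** *Let $Y$ be an ideal.*

1. *If $\mathcal S\in Y$ is a set of boxes, then the complement of $\bigcup\mathcal S$ is coded in $Y$.*
2. *Boxes are coded in $Y$, and $\{w\}$ is coded in $Y$ exactly when $w\in Y$. The closed sets coded in $Y$ are closed under finite intersections, products, permutations of coordinates, projections, and sections at tuples from $Y$.*
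3. *If $C$ is coded in $Y$, then*
$$C^-=\{\bar u\in C:\bar u\text{ has no }\bar k\text{-neighbour in }C\}$$
*is closed, $\bar k$-free and coded in $Y$.*

*Proof.* 1) By compactness, a box meets the complement exactly when it is not covered by finitely many members of $\mathcal S$. This is arithmetical in $\mathcal S$.

2) For intersections use (1). Codes for products, permutations and projections are computed directly, and projections are closed by compactness. A section is a projection of an intersection with a product.

3) Being neighbours is an open relation. So $C^-$ is obtained from $C$ by removing each box $O$ for which there is a box $O'$ meeting $C$, with every member of $O$ a neighbour of every member of $O'$. By compactness, this set of boxes is arithmetical in $\rho$ and the code of $C$. Freeness is clear. ∎

**Definition 1.4.** A *chain* $f$ consists of an ideal $T=T^f$ and, for each $z\in\mathrm{Dom}(f):=T\setminus Y_*$, an ideal $Y_z\subseteq T$ and a colour $\varphi(z)\in\{0,1\}$, such that:

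- (a) for $z,w\in\mathrm{Dom}(f)$, either $Y_z=Y_w$, or $Y_z\cup\{z\}\subseteq Y_w$, or $Y_w\cup\{w\}\subseteq Y_z$;
- (b) for each $z\in\mathrm{Dom}(f)$, the restriction of $\varphi$ to $\{w:Y_w=Y_z\}$ is good over $Y_z$.

Let $\mathbb P$ be the set of chains. We put $f\le f'$ if:

- (α) $T^f\subseteq T^{f'}$, and the two chains give the same $Y_z$ and $\varphi(z)$ to each $z\in\mathrm{Dom}(f)$;
- (β) $T^f\subseteq Y_w$ for every $w\in T^{f'}\setminus T^f$.

**Definition 1.5.** A condition of $\mathbb Q=\mathbb Q_{\bar G}$ is a pair $(f,s)$ such that:

- (a) $f$ is a chain, and $s$ is a finite partial function from $\mathrm{Dom}(f)$ to $\omega$;
- (b) $s(z)\equiv\varphi(z)\pmod 2$ for $z\in\mathrm{Dom}(s)$;
- (c) if $z\ne w$ and $s(z)=s(w)=k$, then $(z,w)\in G_k$.

We put $(f,s)\le(f',s')$ if $f\le f'$ and $s\subseteq s'$.

**Proposition 1.6.**

1. *The union of an increasing $\omega$-sequence of chains is a chain, and is an upper bound of the sequence.*
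2. *Conditions $(f^1,s^1)$ and $(f^2,s^2)$ are compatible exactly when $f^1,f^2$ are comparable and $s^1\cup s^2$ is a function satisfying 1.5(c).*
3. *When countable sets are coded by enumerations, membership in $\mathbb Q$, the order and incompatibility are arithmetical in $\rho$.*

*Proof.* 1) An increasing union of ideals is an ideal. Each remaining demand concerns finitely many points at a time.

2) Suppose $f^1,f^2\le f$. If some $w$ lies in $T^{f^2}\setminus T^{f^1}$, then $T^{f^1}\subseteq Y_w\subseteq T^{f^2}$. So one of these two ideals includes the other. Both chains are restrictions of $f$, so they are comparable. The rest is immediate.

3) By compactness, freeness of a closed set is arithmetical in its code and $\rho$. All other quantifiers in the definitions range over enumerated countable sets or over arithmetical formulas. For the closure of an ideal it suffices to require closure under join, Turing jump and Turing reducibility. For incompatibility use (2). ∎

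## 2. There are enough neighbours

**Proposition 2.1.** *Let $\varphi$ be finite and good over an ideal $Y$, and let $w\notin Y\cup\mathrm{Dom}(\varphi)$. Then $\varphi\cup\{(w,\varepsilon)\}$ is good over $Y$ for some $\varepsilon<2$.*

*Proof.* Let $\bar z$ list $\mathrm{Dom}(\varphi)$, and suppose that both extensions fail. For each $\varepsilon<2$ there is then a closed set $C_\varepsilon$, coded in $Y$, which contains $\bar z^\frown w$ and is $\varphi(\bar z)^\frown\varepsilon$-free.

[Why? Some subtuple lies in a free closed set coded in $Y$. Adding unrestricted coordinates keeps that set free.]

Let $C=C_0\cap C_1$. Its projection to the coordinates of $\bar z$ is coded in $Y$ and contains $\bar z$. By goodness and 1.3(3), $\bar z$ has a $\varphi(\bar z)$-neighbour $\bar u$ in this projection. Choose $u$ with $\bar u^\frown u\in C$. Choose also a box $O$ containing $\bar z$, all of whose members are $\varphi(\bar z)$-neighbours of $\bar u$.

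If $\bar v\in O$ and $\bar v^\frown v\in C$, then $v=u$. Otherwise $(u,v)\in G_\varepsilon$ for some $\varepsilon$, and $C_\varepsilon$ is not free. Therefore
$$\{v:\bar v^\frown v\in C\text{ for some }\bar v\in O\}$$
is a singleton. It contains $w$, and it is coded in $Y$ by 1.3(2). So $w\in Y$, a contradiction. ∎

**Conclusion 2.2.** *Let $(f,s)\in\mathbb Q$ and let $x\notin Y_*$ be a real.*

1. *Some $(f',s')\ge(f,s)$ has $x\in\mathrm{Dom}(s')$.*
2. *If $x$ lies in no $\langle0\rangle$-free closed set coded in $T^f$, we may also require that $s'(x)$ is even and $Y_x=T^f$.*

*Proof.* If $x\in T^f$, let $f'=f$. This does not happen under the hypothesis of (2).

Otherwise take an ideal $T'\supseteq T^f\cup\{x\}$, and list $T'\setminus T^f$ in order type at most $\omega$, starting with $x$. Colour these points one at a time by 2.1, so that the colouring is good over $T^f$. In case (2) we may start with $\varphi(x)=0$. Put $Y_w=T^f$ for each new point $w$. No old point $z$ has $Y_z=T^f$, since $z\notin Y_z$. So we obtain a chain $f'\ge f$.

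Finally, if $x\notin\mathrm{Dom}(s)$, give it a value of the right parity outside the range of $s$. ∎

**Proposition 2.3.** *Let $f$ be a chain and $\bar z$ a tuple of distinct members of $\mathrm{Dom}(f)$. Suppose that $\bar z\in C$, where $C$ is closed and coded in every $Y_{z_i}$. Then $\bar z$ has a $\varphi(\bar z)$-neighbour in $C$.*

*Proof.* It suffices to show that no such $C$ is $\varphi(\bar z)$-free. Indeed, $C^-$ is free and is coded in every $Y_{z_i}$ by 1.3(3), so it will follow that $\bar z\notin C^-$.

We use induction on the number of distinct ideals among the $Y_{z_i}$. For the empty tuple there is nothing to prove. Otherwise let $Y$ be the largest of these ideals. Permuting coordinates, write $\bar z=\bar y^\frown\bar w$, where $\bar w$ lists the entries whose ideal is $Y$. By 1.4(a), the entries of $\bar y$ belong to $Y$.

The section $\{\bar v:\bar y^\frown\bar v\in C\}$ is coded in $Y$ and contains $\bar w$. By 1.4(b) it is not $\varphi(\bar w)$-free. So it meets two boxes $O,O'$ such that every member of $O$ is a $\varphi(\bar w)$-neighbour of every member of $O'$. Let
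$$C^*=\{\bar u:\text{ the section of $C$ at $\bar u$ meets both $O$ and $O'$}\}.$$
By 1.3(2), $C^*$ is closed and is coded in every ideal in which $C$ is coded. It contains $\bar y$. By the induction hypothesis, $C^*$ contains $\varphi(\bar y)$-neighbours $\bar u,\bar u'$. Extend $\bar u$ by a member of $O$, and $\bar u'$ by a member of $O'$, to get members of $C$. These are $\varphi(\bar z)$-neighbours. ∎

## 3. The forcing is Souslin proper

The usual properness proof reflects a condition into the model by elementarity. A candidate need not be elementary, so we reflect a $\Sigma^1_1$ statement about a closed set instead.

**Theorem 3.1.** *$\mathbb Q_{\bar G}$ is Souslin proper.*

*Proof.* Clause 0.2(2)(a) holds by 1.6(3).

Let $N$ be a candidate with $\rho\in N$, and let $(f_0,s_0)\in\mathbb Q^N$. The definitions of §1 are absolute for $N$, and §§1–2 hold in $N$. Choose $f_0\le f_1\le\cdots$ in $\mathbb P^N$, meeting every dense open subset of $\mathbb P^N$ that belongs to $N$. Let $f$ be the union. By 1.6(1) it is a chain, and by 2.2(1) we have $T^f=N\cap2^\omega$. We show that $(f,s_0)$ is as required.

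Let $D\in N$ be dense and open in $\mathbb Q^N$, and let $(f',s)\ge(f,s_0)$. We must find a member of $D$ compatible with $(f',s)$.

Let $s^-=s\restriction N$, and let $\bar z=\langle z_i:i<n\rangle$ list $\mathrm{Dom}(s)\setminus N$. Put $k_i=s(z_i)$. Then $s^-,\bar k\in N$, and by 1.4(β):

$(*)_1$ $\quad N\cap2^\omega\subseteq Y_{z_i}$ for every $i<n$.

Say that a finite function $t$ from reals to $\omega$ *accepts* $\bar v\in(2^\omega)^n$ if
$$(w,v_i)\in G_{k_i}\quad\text{whenever } i<n,\ w\in\mathrm{Dom}(t)\text{ and }t(w)=k_i.$$
The tuples accepted by $t$ form an open set.

Say that $h\in\mathbb P^N$ *clears* a box $O$ if there is $t\supseteq s^-$ such that $(h,t)\in D$ and $t$ accepts every member of $O$. By compactness the last demand is arithmetical, so $N$ computes this relation correctly. As $D$ is open, a box cleared by $h$ is cleared by every extension of $h$ in $\mathbb P^N$. We can choose $h_0$ among the $f_\ell$ such that $\mathrm{Dom}(s^-)\subseteq\mathrm{Dom}(h_0)$ and:

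$(*)_2$ $\quad$ every box cleared by some $h\ge h_0$ in $\mathbb P^N$ is cleared by $h_0$.

[Why? There are countably many boxes, and 1.6(1) holds in $N$. Treating the boxes one at a time, we see that the chains with this property form a dense open set in $N$.]

Let $B$ be the complement of the union of the boxes cleared by $h_0$. This closed set has a code in $N$. By $(*)_1$ it is coded in every $Y_{z_i}$.

**Case 1:** $\bar z\notin B$.

Then some $(h_0,t)\in D$ has $t\supseteq s^-$ accepting $\bar z$. As $\mathrm{Dom}(t)\subseteq N$, the union $s\cup t$ is a function. It satisfies 1.5(c) because $t$ accepts $\bar z$. So $(f',s\cup t)$ extends both $(f',s)$ and $(h_0,t)$, and we are done.

**Case 2:** $\bar z\in B$.

We show that this is impossible. Consider the statement:

$(*)_3$ $\quad$ there are a condition $(h_1,s_1)\ge(h_0,s^-)$ and a tuple $\bar u\in B$ of distinct members of $\mathrm{Dom}(s_1)$ such that, for each $i<n$, $s_1(u_i)=k_i$ and $B$ is coded in the ideal $Y_{u_i}$ of $h_1$.

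It is $\Sigma^1_1$ with parameters in $N$. It is true, as witnessed by $(f',s)$ and $\bar z$. By Mostowski absoluteness it has witnesses $(h_1,s_1),\bar u$ in $N$. Choose $(h_2,t)\in D$ above $(h_1,s_1)$.

If $w\ne u_i$ and $t(w)=k_i$, then $(w,u_i)\in G_{k_i}$ by 1.5(c). These are finitely many open conditions. So there is a box $W$ containing $\bar u$ such that:

$(*)_4$ $\quad$ if $\bar v\in W$, $i<n$, $w\ne u_i$ and $t(w)=k_i$, then $(w,v_i)\in G_{k_i}$.

Apply 2.3 to the chain $h_1$, the tuple $\bar u$ and the closed set $B\cap W$. We get $\bar v\in B\cap W$ with $(u_i,v_i)\in G_{k_i}$ for every $i<n$. Together with $(*)_4$, this says that $t$ accepts $\bar v$.

Hence $h_2$ clears a box containing $\bar v$. By $(*)_2$, so does $h_0$. This contradicts $\bar v\in B$. ∎

**Remark 3.2.**

1. Souslin proper forcing notions are $(\aleph_0,\aleph_0)$-nep, see [Sh1, §2]. For $\mathbb Q_{\bar G}$ this is direct. Its definition is arithmetical, and the transitive collapse of a candidate in the sense of [Sh1] moves no real. We assume only that the set theory fixed there includes the finite part of ZFC used above. So each axiom in 0.3 implies $\mathrm{Ax}(\mathbb Q_{\bar G})$ for all covers $\bar G$.
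2. By compactness, "$\rho$ codes a cover" is arithmetical. So the disjoint sum of all the $\mathbb Q_{\bar G}$ is a single parameter-free arithmetical Souslin proper forcing notion. Sections 4 and 5 use only the forcing axiom for this one notion, applied above each of its conditions.

## 4. One forcing serves every set of reals

**Hypothesis 4.1.** In this section and the next, $\mathrm{Ax}(\mathbb Q_{\bar G})$ holds for every cover $\bar G$.

Let $H\subseteq\mathbb Q_{\bar G}$ be directed. Its members agree on $Y_z$ wherever it is defined. Also $s_H=\bigcup\{s:(f,s)\in H\}$ is a function, and $s_H^{-1}\{k\}$ is a $G_k$-clique for every $k$.

**Theorem 4.2.** *OCA holds.*

*Proof.* Let $X,G$ be as in OCA. We may assume that $X\subseteq2^\omega$ and that $G$ is the trace on $X$ of an open, symmetric, irreflexive $G_0\subseteq(2^\omega)^2$.

[Why? Given a countable base $\langle U_n:n<\omega\rangle$, identify $x$ with the characteristic function of $\{n:x\in U_n\}$. This refines the topology, so $G$ stays open. Let $G_0$ be the union of the boxes that miss the diagonal and whose trace on $X^2$ is included in $G$.]

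Let $G_1$ be the set of all pairs of distinct reals, so that $\bar G$ is a cover. Suppose that $X$ is not a countable union of sets without $G$-edges. Fix distinct reals $e_\xi$ for $\xi<\omega_1$, and let
$$D_\xi=\{(f,s):\text{ for some }x\in X\cap\mathrm{Dom}(s),\ s(x)\text{ is even and }e_\xi\in Y_x\}.$$

Each $D_\xi$ is dense. Indeed, given $(f,s)$, we may assume $e_\xi\in T^f$ by 2.2(1). Only countably many $\langle0\rangle$-free closed sets are coded in $T^f$, so some $x\in X$ lies in none of them. Now use 2.2(2).

Let $H$ be directed and meet every $D_\xi$. Each $Y_x$ is countable, so a single $x$ serves only countably many $\xi$. Hence $s_H(x)$ is defined and even for uncountably many $x\in X$. For some even $k$, the set $X\cap s_H^{-1}\{k\}$ is an uncountable $G$-clique. ∎

A colouring of $[Z]^2$ is *continuous* if it is locally constant as a function of ordered pairs of distinct points.

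**Proposition 4.3.** *Let $Z$ be a closed subset of $\omega^\omega\times\omega^\omega$, and let $d:[Z]^2\to2$ be continuous. Then every $A\subseteq Z$ of size at most $\aleph_1$ is a countable union of $d$-homogeneous sets.*

*Proof.* By 4.2 and 0.6 we have $\mathfrak b>\aleph_1$. So $A$ is covered by countably many compact subsets of $Z$. Each of these is countable, or is the union of a countable set and a copy of $2^\omega$. We may therefore replace $Z$ by $2^\omega$.

Let $G_\varepsilon$ be the set of pairs of colour $\varepsilon$. Then $\bar G$ is a cover. By 2.2(1) there is a directed $H$ with $A\setminus Y_*\subseteq\mathrm{Dom}(s_H)$. The fibres of $s_H$ are homogeneous, and $Y_*$ is countable. ∎

## 5. The continuum is $\aleph_2$

To use 4.3, we need a coding map that is defined and continuous on all pairs from a closed set.

Let $I\subseteq\omega^\omega$ be the closed set of strictly increasing functions, and let $Z=I\times I$. For $x,y\in I$ let $\Delta(x,y)$ be the first place where they differ, with $\Delta(x,x)=\infty$.

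**Definition 5.1.**

1. For $x,y\in I$ and $M<\omega$, list in increasing order the numbers below $M$ that lie in the range of exactly one of $x,y$. Label each number by the function to which it belongs. Let $\mathrm{alt}(x,y,M)$ be the number of maximal runs of equal labels.
2. For distinct $a=(x,x')$ and $b=(y,y')$ in $Z$, put
$$\Delta(a,b)=\min\{\Delta(x,y),\Delta(x',y')\}.$$
If $m=\Delta(x',y')<\Delta(x,y)$, let
$$c(a,b)=\mathrm{alt}\big(x,y,\max\{x'(m),y'(m)\}\big).$$
Otherwise let $c(a,b)=0$.

The colouring $c:[Z]^2\to\omega$ is continuous. Indeed, the first $\Delta(a,b)+1$ values of the four functions determine which case applies. In the first case they also determine the bound $M$, and the first $M$ values of $x$ and $y$ determine $\mathrm{alt}(x,y,M)$.

**Proposition 5.2.** *Let $A\subseteq I$ be unbounded, and let $A\times A=\bigcup_{n<\omega}X_n$. Then there are $n,m$ such that, for every $k\ge1$, some distinct $a,b\in X_n$ satisfy $\Delta(a,b)=m$ and $c(a,b)=k$.*

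*Proof.* The bounded sets form a $\sigma$-ideal. Given $S\subseteq I$, call a finite sequence $u$ *heavy* for $S$ if the members of $S$ extending $u$ form an unbounded set. Call $u$ *splitting* for $S$ if $u^\frown j$ is heavy for infinitely many $j$. Then:

$(*)$ $\quad$ every heavy sequence has a splitting extension.

[Why? Otherwise the heavy extensions of $u$ form a finitely branching tree, whose set of branches is bounded. Every other member of $S$ extending $u$ extends one of countably many sequences that are not heavy. So $u$ is not heavy.]

For $x\in A$ choose $n(x)$ such that $\{x':(x,x')\in X_{n(x)}\}$ is unbounded, and choose $t(x)$ splitting for this section. Fix $n,t$ such that
$$S=\{x\in A:n(x)=n,\ t(x)=t\}$$
is unbounded. Let $m$ be the length of $t$, and put
$$S_M=\{x\in S:(x,x')\in X_n\text{ for some }x'\text{ extending }t^\frown M\}.$$
Every $x\in S$ belongs to $S_M$ for infinitely many $M$. Fix $M'$ such that $S'=S_{M'}$ is unbounded. From now on "heavy" and "splitting" refer to $S'$.

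Let $k\ge1$. Start with $u=v$, a splitting sequence of length greater than $m$. A *move on $u$* appends a number $j$, larger than all current entries of $u$ and $v$, such that $u^\frown j$ is heavy. It then extends the result to a splitting sequence, using $(*)$. A move on $v$ is defined in the same way. Make $k$ moves, alternating between the two sequences and ending with a move on $u$.

Now choose, in this order:

- (i) $x\in S'$ extending $u$;
- (ii) $M>M'$, larger than all entries of $u$ and $v$, with $x\in S_M$;
- (iii) $y\in S'$ extending $v^\frown j$ for some $j>M$;
- (iv) $x'$ extending $t^\frown M$ and $y'$ extending $t^\frown M'$, such that $a=(x,x')$ and $b=(y,y')$ belong to $X_n$.

Then $\Delta(x',y')=m<\Delta(x,y)$. So $\Delta(a,b)=m$ and $c(a,b)=\mathrm{alt}(x,y,M)$. Each move contributed one run. Further entries of $x$ below $M$ only lengthen the last run, and $y$ has no further entries below $M$. Hence $c(a,b)=k$. ∎

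**Theorem 5.3.** $2^{\aleph_0}=\aleph_2$.

*Proof.* By 4.2 and 0.6 we have $\mathfrak b=\aleph_2$, so $2^{\aleph_0}\ge\aleph_2$. Fix an unbounded set $A=\{x_\alpha:\alpha<\omega_2\}\subseteq I$. For $\gamma<\omega_2$ let
$$Z_\gamma=\{(x_\alpha,x_\beta):\alpha,\beta<\gamma\}.$$
Let $\langle\sigma_k:1\le k<\omega\rangle$ list $2^{<\omega}$, and let $\sigma_0$ be empty. Define continuous colourings $d_n:[Z]^2\to2$ by
$$d_n(a,b)=\sigma_{c(a,b)}(n),$$
with value $0$ when the right side is undefined.

For each $\gamma$ and $n$, use 4.3 to partition $Z_\gamma$ into countably many $d_n$-homogeneous pieces. For $a\in Z_\gamma$ let $r_{\gamma,a}(n)$ be the colour of the piece containing $a$, taking $0$ if that piece is a singleton. This defines at most $\aleph_2$ reals $r_{\gamma,a}$. We show that every $r\in2^\omega$ is one of them.

Let $G^r$ be the set of pairs of distinct $a,b\in A\times A$ such that $\sigma_{c(a,b)}$ is an initial segment of $r$ of length greater than $\Delta(a,b)$. This is an open graph.

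The set $A\times A$ is not a countable union of sets without $G^r$-edges. Indeed, given any countable cover, take $n,m$ from 5.2 and use $k\ge1$ with $\sigma_k=r\restriction(m+1)$.

By OCA there is a $G^r$-clique $K$ of size $\aleph_1$. Choose $\gamma<\omega_2$ with $K\subseteq Z_\gamma$. We claim:

$(*)$ $\quad$ for each $n$, all but countably many $a\in K$ satisfy $r_{\gamma,a}(n)=r(n)$.

[Why? All but countably many points of $K$ lie in a piece of the $n$-th partition that meets $K$ in an uncountable set. Such an intersection contains distinct $b,b'$ with $\Delta(b,b')\ge n$. As $(b,b')\in G^r$, we get $d_n(b,b')=r(n)$. So the piece has colour $r(n)$.]

By $(*)$, some $a\in K$ has $r_{\gamma,a}=r$. ∎

**Proof of Theorem 0.4.** By 1.6(3) and 3.1, the assumption implies Hypothesis 4.1. Apply 4.2 and 5.3. ∎

## 6. But $2^{\aleph_1}$ may be large

The consistency of the nep axioms is obtained in [Sh1, §5] from $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. For Souslin proper forcing, a standard reflection argument removes the second assumption.

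We use the following facts from [Sh2, Ch. III]. Assume CH, and let $\langle\mathbb P_\alpha:\alpha\le\omega_2\rangle$ be a countable support iteration of proper forcing notions, each forced to have size at most continuum. Then:

- (a) $\mathbb P_{\omega_2}$ is proper and satisfies the $\aleph_2$-c.c., so it preserves cardinals;
- (b) $\mathbb P_\alpha$ forces CH for $\alpha<\omega_2$;
- (c) if $\delta\le\omega_2$ has uncountable cofinality, every real added by $\mathbb P_\delta$ appears at an earlier stage.

**Proof of Theorem 0.5.** At each stage, force with the disjoint sum of all Souslin proper forcing notions of the current model, indexed by their codes. This sum is proper and has size continuum. Write $\mathbf V_\alpha$ for the extension by $\mathbb P_\alpha$.

Suppose that $p\in\mathbb P_{\omega_2}$ forces that $\dot{\mathbb Q}$ is Souslin proper and that $\dot D_\xi\subseteq\dot{\mathbb Q}$ is dense for each $\xi<\omega_1$. Increasing $p$, we may assume that the code of $\dot{\mathbb Q}$ is a $\mathbb P_\alpha$-name and that $p\in\mathbb P_\alpha$, for some $\alpha<\omega_2$. Then $p$ forces that this code defines a Souslin proper forcing notion in every $\mathbf V_\delta$ with $\delta\ge\alpha$.

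[Why? That the code defines a quasi order and its incompatibility relation is $\Pi^1_2$. For a fixed candidate and a fixed condition, the existence of $q$ as in 0.2(2)(b) is $\Sigma^1_2$. Use Shoenfield absoluteness.]

For $\beta<\omega_2$ let $\langle\dot r_{\beta,i}:i<\omega_1\rangle$ name a list of the reals of $\mathbf V_\beta$. For each $\beta,i,\xi$ fix a maximal antichain above $p$ whose members:

- (i) decide whether $\dot r_{\beta,i}\in\dot{\mathbb Q}$, and whether $\dot r_{\beta,i}\in\dot D_\xi$;
- (ii) if the first answer is yes, specify $\beta',i'$ and force $\dot r_{\beta,i}\le\dot r_{\beta',i'}\in\dot D_\xi$.

By the $\aleph_2$-c.c. there is $\delta\in(\alpha,\omega_2)$ of cofinality $\omega_1$ such that, whenever $\beta<\delta$, these antichains lie in $\mathbb P_\delta$ and all the $\beta'$ they specify are below $\delta$. By (c) and $\Sigma^1_1$ absoluteness, $p$ forces that each $\dot D_\xi\cap\mathbf V_\delta$ belongs to $\mathbf V_\delta$ and is dense in $\dot{\mathbb Q}^{\mathbf V_\delta}$.

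Extend $p$ at coordinate $\delta$ so that it selects the summand $\dot{\mathbb Q}^{\mathbf V_\delta}$. The generic filter added there is a directed subset of $\dot{\mathbb Q}$ that meets every $\dot D_\xi$. So the axiom is forced.

As cardinals are preserved, $2^{\aleph_1}$ is at least as large as in the ground model. ∎

**Conclusion 6.1.** *If ZFC is consistent, then so is ZFC + $\mathrm{Ax}[\text{Souslin proper}]$ + OCA + $2^{\aleph_0}=\aleph_2<2^{\aleph_1}$. In particular, the hypothesis of 0.4 does not imply $\mathrm{MA}_{\aleph_1}$, and so does not imply the bounded form of PFA.*

That OCA alone does not imply $\mathrm{MA}_{\aleph_1}$ was already known; see Farah [Fa].

## 7. Open problems

**Problem 7.1.** Does the bounded forcing axiom for Souslin proper forcing imply $2^{\aleph_0}=\aleph_2$? Here only maximal antichains of size at most $\aleph_1$ in the Boolean completion have to be met.

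**Problem 7.2.** Is the axiom for $\omega^\omega$-bounding Souslin proper forcing notions consistent with $2^{\aleph_0}>\aleph_2$?

**Problem 7.3.** Does $\mathrm{Ax}[\text{Souslin proper}]$ imply the full axiom of [ARS]? That is, does 4.3 hold for colourings that are defined and continuous only on $[A]^2$?

## References

[AM] D. Asperó and M. A. Mota, *Forcing consequences of PFA together with the continuum large*, Trans. Amer. Math. Soc. 367 (2015), 6103–6129.

[ARS] U. Abraham, M. Rubin and S. Shelah, *On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types*, Ann. Pure Appl. Logic 29 (1985), 123–206.

[Fa] I. Farah, *OCA and towers in $\mathcal P(\mathbb N)/\mathrm{fin}$*, Comment. Math. Univ. Carolin. 37 (1996), 861–866.

[JS] J. Ihoda (H. Judah) and S. Shelah, *Souslin forcing*, J. Symbolic Logic 53 (1988), 1188–1207.

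[Mo1] J. T. Moore, *Open colorings, the continuum and the second uncountable cardinal*, Proc. Amer. Math. Soc. 130 (2002), 2753–2759.

[Mo2] J. T. Moore, *Set mapping reflection*, J. Math. Log. 5 (2005), 87–97.

[Sh1] S. Shelah, *Properness without elementaricity*, J. Appl. Anal. 10 (2004), 169–289. Section numbers refer to the arXiv version of December 1997.

[Sh2] S. Shelah, *Proper and Improper Forcing*, 2nd ed., Springer, 1998.

[To] S. Todorcevic, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.

[Ve] B. Veličković, *Forcing axioms and stationary sets*, Adv. Math. 94 (1992), 256–284.

[VW] B. Veličković and W. H. Woodin, *Complexity of reals in inner models of set theory*, Ann. Pure Appl. Logic 92 (1998), 283–295.
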